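\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Ms}{\mathbb M}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\dep}{{\rm dep}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\vk}{\varkappa}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Continuity of the stress in planar Hencky plasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elasto-plasticity, Hencky model, Regularity, Riemann invariants, Wente's inequality}

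\begin{abstract}
We prove that the stress tensor of the planar, vectorial Hencky model of perfect plasticity is continuous in the interior of the body. The result holds for the Von Mises and Tresca criteria, and for the Drucker-Prager and Mohr-Coulomb criteria with the exception of one value of the friction coefficient. Nothing is assumed about the plastic zone or the plastic strain. As a corollary, the flow rule holds in its classical pointwise form and, away from the vertex of the yield cone, the direction of the plastic strain is a continuous function.
\end{abstract}

\maketitle

\section{Introduction}

An elastic, perfectly plastic body responds linearly as long as its stress stays inside a fixed convex set $K$, and it may flow once the stress reaches $\partial K$. The static version of this law is the Hencky model. For a body occupying an open set $\Om\subset\R^2$ and loaded by a force $f$, the displacement $u$, the stress $\sigma$, and the plastic strain $p$ satisfy
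\begin{equation}\label{eq:hencky}
-\Div\sigma=f,\qquad Eu=\CC^{-1}\sigma+p,\qquad \sigma\in K,\qquad p\in N_K(\sigma).
\end{equation}
Here $Eu$ is the symmetric gradient, $\CC$ is the elasticity tensor, and $N_K(\sigma)$ is the normal cone to $K$ at $\sigma$. We consider the sets
$$K=\{\sigma:\ |\sigma_D|+\alpha\,\tr\sigma\le\kappa\},\qquad \alpha\ge0,\quad\kappa>0,$$
where $\sigma_D$ is the deviatoric part of $\sigma$. In the plane, $\alpha=0$ gives both the Von Mises and the Tresca criterion, and $\alpha>0$ gives both the Drucker-Prager and the Mohr-Coulomb criterion.\medskip

The displacement need not be unique and may jump, so that $p$ is only a measure (see \cite{AG,T}). The stress is unique and better behaved. Seregin proved that $\sigma\in H^1_{\rm loc}$, for the Von Mises criterion in \cite{S1} and for the planar Mohr-Coulomb criterion in \cite{S2}. These results were extended to quasi-static evolutions by Bensoussan and Frehse \cite{BeF} and Demyanov \cite{Dem} in the first case, and by Babadjian and Mora \cite{BM} in the second case, when $\alpha\ne1/\sqrt2$. Other smooth criteria are treated in \cite{BGM}. For the Von Mises criterion, $BMO$ estimates are proved in \cite{BuF}, and the partial regularity theory of the elastic zone is presented in \cite{FS}.

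In dimension two these results stop just short of continuity. They allow the pressure to be unbounded near a point, and the principal axes of the stress to turn infinitely many times as the point is approached. This is why the flow rule is written in \cite{FGM,BM,BGM} by means of a quasi-continuous representative of $\sigma$. Criteria for local continuity in two-dimensional problems were given by Seregin \cite{S3}. For the scalar model, Babadjian and Francfort \cite{BFr} use \cite{JOP} to show that the stress is locally Lipschitz in convex open subsets of the plastic zone, and they observe that the corresponding tools are missing in the vectorial case. To our knowledge, neither continuity nor local boundedness of $\sigma$ has been proved for the vectorial system \eqref{eq:hencky} without further hypotheses on the solution.\medskip

We prove here that $\sigma$ is continuous in $\Om$ whenever $\alpha\neq1/\sqrt2$ and $f$ is locally Lipschitz (Theorem~\ref{thm:main}). The elasticity tensor may be anisotropic, and the boundary conditions may be of mixed type.

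Let us describe the proof when $f=0$ and $\CC$ is the identity. The field $X=\sigma-(\tr\sigma)\Id$ is then locally a Hessian, the constraint takes the form $G(X)\le0$, and the compatibility of the strain reads
\begin{equation}\label{eq:formal}
\Div\Div\big(X+\mu\,DG(X)\big)=0,\qquad \mu\ge0,\qquad \mu\,G(X)=0.
\end{equation}
The $H^1$ estimate amounts to testing \eqref{eq:formal} with $\varphi^2\,\tr X$, where $\varphi$ is a cut-off function. This produces the term $\int\mu|\nabla\varphi|^2$. If $\varphi$ lives at scale $r$ around a point of a slip line, that term is of order $1/r$, and no decay of the energy can be deduced.

We therefore place the cut-off in the space of stresses, and test \eqref{eq:formal} with a function $\Psi(X)$. If $\alpha<1/\sqrt2$, the equilibrium equations on the yield surface form a hyperbolic system, whose Riemann invariants $\xi,\eta$ are those of the classical slip line theory (see \cite{Hill}). We show that the whole contribution of $\mu$ has a favorable sign as soon as
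$$\Psi_\xi\ge0,\qquad\Psi_\eta\ge0,\qquad 4(1-2\alpha^2)\,\Psi_{\xi\eta}^2\le\Psi_\xi\Psi_\eta .$$
These conditions leave enough room to construct a function $\Psi$ that vanishes near one prescribed state and is affine and increasing near another. If $\alpha>1/\sqrt2$, convex increasing functions play the same role. The remaining errors are cubic in $\nabla X$: some are Jacobians, to which Wente's inequality applies, and the others carry the distance of $X$ from the yield surface as a factor. The outcome is the following estimate (Proposition~\ref{prop:key}). If the average of the stress changes by $\lambda$ across an annulus where its Dirichlet energy is $\omega^2\ll1$, then the energy in the hole of the annulus is at most $\lambda^{-q}\omega^3$. An iteration in the spirit of De Giorgi then shows that the averages cannot drift at small scales.

As in \cite{BM}, the computations are carried out on a Perzyna approximation. We also use Widman's hole-filling technique \cite{Wi} and the Courant-Lebesgue choice of circles. The argument gives no modulus of continuity, and it does not cover the parabolic value $\alpha=1/\sqrt2$ or quasi-static evolutions.\medskip

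Section~\ref{sec:2} contains the setting and the main result. In Section~\ref{sec:3} we introduce the approximation and derive uniform estimates. The test functions are constructed in Section~\ref{sec:4}, and the main theorem is proved in Section~\ref{sec:5}. Section~\ref{sec:6} gives the consequences for the flow rule.

\section{Mathematical formulation of the problem}\label{sec:2}

\subsection{Notation}

\subsubsection{Vectors and matrices}
We write $\Ms$ for the space of symmetric $2\times2$ matrices, with the Frobenius product $Z:Z'$, and we set $Z_D=Z-\frac12(\tr Z)\Id$. Inequalities between matrices are meant in the sense of quadratic forms, and $\odot$ is the symmetric tensor product. For $\Psi:\Ms\to\R$, we denote by $D\Psi\in\Ms$ the gradient and by $D^2\Psi[\cdot,\cdot]$ the Hessian. Repeated indices are summed.

\subsubsection{Averages on circles}
If $h$ is of class $H^1$, we denote by $\av h_{x,r}$ its average on $\partial B_r(x)$, and we omit the center when it is clear. By integration along rays,
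\begin{equation}\label{eq:C1}
|\av h_r-\av h_R|\le\sqrt{\log(R/r)}\,\|\nabla h\|_{L^2(B_R\setminus B_r)} .
\end{equation}
By the trace and Poincar\'e inequalities, if $|y-x|=t$ then
\begin{equation}\label{eq:C2}
|\av h_{y,t/2}-\av h_{x,t}|\le C\|\nabla h\|_{L^2(B_{2t}(x)\setminus B_{t/2}(x))}.
\end{equation}
By Fubini's theorem and \eqref{eq:C1}, there is a set of positive measure of radii $t\in(R/2,R)$ such that
\begin{equation}\label{eq:C3}
\sup_{\partial B_t}|h-\av h_R|^2+t\int_{\partial B_t}|\nabla h|^2\le C\int_{B_R\setminus B_{R/2}}|\nabla h|^2 .
\end{equation}

\subsubsection{Two classical inequalities}
We set $\{g,h\}_{jk}=\partial_jg\,\partial_kh-\partial_kg\,\partial_jh$. If $B$ is a disc and $g,h\in H^1(B)$, then $\int_B\{g,h\}_{jk}$ depends only on the traces of $g$ and $h$. Wente's inequality (see \cite{W} and \cite[Appendix]{BC}) states that, for $a\in H^1_0(B)\cap L^\infty(B)$ and with a universal constant,
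\begin{equation}\label{eq:wente}
\Big|\int_Ba\,\{g,h\}_{jk}\Big|\le C\|\nabla a\|_{L^2}\|\nabla g\|_{L^2}\|\nabla h\|_{L^2}.
\end{equation}
If $O\subset\R^2$ is a bounded Lipschitz domain and $v\in H^1(O;\R^2)$, there is an infinitesimal rigid motion $\mathsf r$ such that
\begin{equation}\label{eq:korn}
\|v-\mathsf r\|_{L^2(O)}\le C\|Ev\|_{L^1(O)},
\end{equation}
with a constant that is invariant under dilations of $O$ (see \cite{T}).

\subsection{Description of the model}

\subsubsection{The body and the material}
We assume that
\begin{equation}\label{A1}\tag{$A_1$}
\Om\subset\R^2\text{ is bounded, connected, open, and has Lipschitz boundary,}
\end{equation}
\begin{equation}\tag{$A_2$}
\CC:\Ms\to\Ms\text{ is linear, symmetric, and positive definite,}
\end{equation}
\begin{equation}\tag{$A_3$}
K=\{\tau\in\Ms:\ |\tau_D|+\alpha\,\tr\tau\le\kappa\},\quad\text{with }\alpha\ge0,\ \kappa>0.
\end{equation}

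\subsubsection{Boundary conditions}
These are encoded by a displacement $w$ and a space $V$:
\begin{equation}\tag{$A_4$}
w\in H^1(\Om;\R^2),\qquad V\text{ is a closed subspace of }H^1(\Om;\R^2)\text{ containing }H^1_0(\Om;\R^2).
\end{equation}
Typically, $V$ consists of the fields that vanish on the Dirichlet part of $\partial\Om$.

\subsubsection{External forces}
We impose the safe load condition: there are $\chi\in L^2(\Om;\Ms)$ and $\delta_0>0$ such that
\begin{equation}\label{A5}\tag{$A_5$}
-\Div\chi=f\in W^{1,\infty}_{\rm loc}(\Om;\R^2),\qquad|\chi_D|+\alpha\,\tr\chi\le\kappa-\delta_0\quad\text{a.e.\ in }\Om .
\end{equation}
The stresses that balance the same body and surface forces as $\chi$ form the affine space
$$\mathcal S=\Big\{\tau\in L^2(\Om;\Ms):\ \int_\Om(\tau-\chi):Ev=0\ \text{ for all }v\in V\Big\}.$$

\subsubsection{The stress}
According to the Haar-K\'arm\'an principle (see \cite{T,FS}), the stress $\sigma$ of the Hencky model is the unique minimizer of
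$$\mathcal F(\tau)=\int_\Om\Big(\frac12\CC^{-1}\tau:\tau-\tau:Ew\Big)$$
among all $\tau\in\mathcal S$ with $\tau\in K$ a.e.\ in $\Om$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume \eqref{A1}--\eqref{A5} and $\alpha\ne1/\sqrt2$. Then the stress $\sigma$ has a representative that is continuous in $\Om$.
\end{thm}

These assumptions are in force from now on. Multiplying $\kappa,\delta_0,w,\chi,f$ by a constant, we may suppose that $\kappa=\sqrt2$. We fix an open set $\Om'\subset\subset\Om$. The letters $C,c$ denote positive constants that may depend on the data and on $\Om'$, but never on the parameter $\e$ introduced below.

\section{Perzyna approximations}\label{sec:3}

For $\e\in(0,1)$, let $\sigma_\e$ be the minimizer over $\mathcal S$ of $\mathcal F(\tau)+\frac1{2\e}\int_\Om\dist^2(\tau,K)$, and set $p_\e=(\sigma_\e-\Pi_K\sigma_\e)/\e$, where $\Pi_K$ is the projection onto $K$. By Korn's inequality, $\{Ev:v\in V\}$ is closed in $L^2$. The Euler equation thus provides $u_\e\in w+V$ such that
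$$Eu_\e=\CC^{-1}\sigma_\e+p_\e,\qquad-\Div\sigma_\e=f .$$
We multiply the first equation by $\sigma_\e-\chi$ and integrate. Since \eqref{A5} gives $p_\e:(\sigma_\e-\chi)\ge\e|p_\e|^2+c|p_\e|$, we obtain
\begin{equation}\label{eq:energy}
\|\sigma_\e\|_{L^2(\Om)}+\|p_\e\|_{L^1(\Om)}+\sqrt\e\,\|p_\e\|_{L^2(\Om)}+\|u_\e\|_{L^2(\Om)}\le C .
\end{equation}
For the last term we have used \eqref{eq:korn} and subtracted a rigid motion from $u_\e$; the boundary condition will not be needed again. Any weak limit of $\sigma_\e$ belongs to $\mathcal S$ and takes values in $K$. Since $\mathcal F(\sigma_\e)\le\mathcal F(\sigma)$, it follows that $\sigma_\e\rightharpoonup\sigma$ in $L^2$.

For fixed $\e$, the stress $\sigma_\e$ is a Lipschitz and strongly monotone function of $Eu_\e$. The method of difference quotients then gives $u_\e\in H^2_{\rm loc}$ and $\sigma_\e,p_\e\in H^1_{\rm loc}$.

\subsection{The reflected stress}

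The map $Z\mapsto Z^*:=Z-(\tr Z)\Id$ is an orthogonal involution of $\Ms$. Omitting the index $\e$, we set
$$X=\sigma_\e^*,\qquad P=p_\e^*,\qquad Y=(Eu_\e)^*=\Aa X+P,$$
where $\Aa Z=(\CC^{-1}Z^*)^*$ is symmetric and positive definite. The equilibrium equations become $\partial_1X_{22}-\partial_2X_{12}=f_1$ and $\partial_2X_{11}-\partial_1X_{12}=f_2$. In other words,
\begin{equation}\label{eq:codazzi}
\partial_iX_{kl}-\partial_kX_{il}\ \text{ is a linear function of $f$, with constant coefficients.}
\end{equation}
The compatibility of $Eu_\e$ becomes $\partial_i\partial_jY_{ij}=0$.

We write $Z\in\Ms$ as
$$Z=m\,\Id+\rho N,\qquad \rho\ge0,\qquad N=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\cos\vartheta\end{pmatrix},\qquad N'=\frac{dN}{d\vartheta},$$
and regard $m,\rho,\vartheta$ as functions of $Z$. We set
$$s=\sqrt2\,\alpha\ne1,\qquad\vk=1+sm,\qquad G=\rho-\vk .$$
Then $K^*=\{G\le0\}$. If $s>0$, this is a cone with vertex $Z_0=-\Id/s$, and $|Z-Z_0|\le C\vk(Z)$ on $K^*$. We call $\Sigma=\partial K^*\cap\{\rho>0\}$ the regular part of the yield surface. Where $\rho>0$ we have
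$$Dm=\tfrac12\Id,\qquad D\vartheta=\frac{N'}{2\rho},\qquad DG=\tfrac12(N-s\Id),\qquad D^2G=\rho\,D\vartheta\otimes D\vartheta .$$

Let $\Pi$ be the projection onto $K^*$, and let $U=\{Z\notin K^*:\Pi Z\in\Sigma\}$. On the open set $U$ one has $Z-\Pi Z=\frac{2G}{1+s^2}DG$, $DG(Z)=DG(\Pi Z)$, and $0<G\le(1+s^2)\rho$. We set
$$d=\dist(X,K^*)=\e|P|,\qquad\D=\partial_kY:\partial_kX ,$$
and we abbreviate $G(X)$, $\rho(X),\dots$ to $G$, $\rho,\dots$ when no confusion can arise. On $\{X\in U\}$ we have $P=\mu\,DG$ with $\mu=\frac{2G}{(1+s^2)\e}$. There $\mu$ is comparable to $|P|$, $G$ is comparable to $d$, and
\begin{equation}\label{eq:dP}
\partial_kP:\partial_lX=\frac\mu G\,\partial_kG\,\partial_lG+\mu\,D^2G[\partial_kX,\partial_lX].
\end{equation}

\begin{lem}\label{lem:pointwise}
Almost everywhere in $\Om'$, the matrix $(\partial_kP:\partial_lX)_{kl}$ is symmetric and nonnegative, and
\begin{equation}\label{eq:coerc}
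\D\ge c|\nabla X|^2+\e|\nabla P|^2,\qquad|P|\,|\nabla X|^2\le C(\rho+d)\,\D+C|P| .
\end{equation}
\end{lem}

\begin{proof}
The first inequality holds because $F=\Id-\Pi$ satisfies $(FZ-FZ'):(Z-Z')\ge|FZ-FZ'|^2$. We have $\nabla P=0$ a.e.\ in $\{X\in K^*\}$, and $\e\nabla P=\nabla X$ a.e.\ in $\{\Pi X=Z_0\}$. The other assertions are clear on these two sets.

On $\{X\in U\}$, symmetry and nonnegativity follow from \eqref{eq:dP}. Moreover,
$$\partial_kX=\partial_km\,(\Id+sN)+\partial_kG\,N+\rho\,\partial_k\vartheta\,N'.$$
Inserting this into \eqref{eq:codazzi} gives $|(\Id+sN)\nabla^\perp m|\le C(|\nabla G|+\rho|\nabla\vartheta|+|f|)$. The eigenvalues of $\Id+sN$ are $1\pm s\ne0$, so that $|\nabla X|^2\le C(|\nabla G|^2+\rho^2|\nabla\vartheta|^2+1)$. We conclude by \eqref{eq:dP} and $G\le C\rho$.
\end{proof}

The next inequality is the form in which we use the compatibility equation.

\begin{lem}\label{lem:identity}
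Let $\Phi\in H^1(\Om)$, $A\in H^1\cap L^\infty(\Om;\Ms)$, and $W\in L^2(\Om;\R^2)$ have compact support in $\Om'$ and satisfy $\partial_i\Phi=A:\partial_iX+W_i$. Then
\begin{multline}\label{eq:identity}
\int A_{kl}\,\partial_kY:\partial_lX+\int A_{kl}\{Y_{ij},X_{il}\}_{jk}+\int W\cdot\Div Y\\
\le C\int\Big(|A||\nabla X|+|P|\big(|A|+|\nabla A|\big)\Big).
\end{multline}
\end{lem}

\begin{proof}
We start from $\int\partial_jY_{ij}\,\partial_i\Phi=0$. By \eqref{eq:codazzi}, up to terms that are trilinear in $(A,\nabla Y,f)$,
$$\partial_jY_{ij}\,A_{kl}\,\partial_iX_{kl}\simeq A_{kl}\,\partial_jY_{ij}\,\partial_kX_{il}
\simeq A_{kl}\{Y_{ij},X_{il}\}_{jk}+A_{kl}\,\partial_kY_{ij}\,\partial_lX_{ij}.$$
In the trilinear terms we write $Y=\Aa X+P$, and we integrate by parts the derivative that falls on $P$.
\end{proof}

\subsection{{\it A priori} estimates}

The first estimate below is the static counterpart of the bounds in \cite{S2,BM}, and a Morrey estimate similar to the third one appears in \cite{BuF}. We give the proofs, since they are needed for this particular approximation.

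\begin{prop}\label{prop:apriori}
The fields $X$ and $P$ are continuous in $\Om$, and there is $\gamma\in(0,1/6)$, independent of $\e$, such that
\begin{equation}\label{eq:apriori}
\int_{\Om'}\D\le C,\qquad\sup_{\Om'}d\le C\e^{1/4},\qquad\int_{B_r}|P|\le Cr^{6\gamma}\quad\text{for all discs }B_r\subset\Om'.
\end{equation}
\end{prop}

\begin{proof}
Since $\Om'$ is arbitrary, each estimate may be used on a larger subdomain once it has been proved.

{\bf Step 1.} Let $\varphi\in C_c^\infty(\Om';[0,1])$ and $I=\int\varphi^4\D$. We apply Lemma~\ref{lem:identity} with $\Phi=\varphi^4m$, $A=\frac12\varphi^4\Id$, and $W=m\nabla\varphi^4$. In the second and third integrals of \eqref{eq:identity} we remove the derivative from $Y$ by parts. Using \eqref{eq:energy}, we find
$$I\le C\int\varphi^3|Y||\nabla X|+C\Big|\int m\,Y:D^2\varphi^4\Big|+C(1+I^{1/2}).$$
We have $Y:D^2\varphi^4=Eu_\e:(D^2\varphi^4)^*$, and $(D^2\varphi^4)^*$ is divergence free. Hence the second integral is at most $C\int\varphi^2|u_\e||\nabla m|\le CI^{1/2}$. By \eqref{eq:coerc},
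$$\int\varphi^3|Y||\nabla X|\le C(1+I^{1/2})+CI^{1/2}\Big(\int\varphi^2|P|(\rho+d)\Big)^{1/2}.$$
Now $P:X_D=\mu\rho$ on $\{X\in U\}$, while $P:X_D\ge0$ and $\rho\le d$ on $\{\Pi X=Z_0\}$. Therefore
$$|P|(\rho+d)\le C\big(P:X_D+\e|P|^2\big),\qquad P:X_D=(Eu_\e-\CC^{-1}\sigma_\e):(\sigma_\e)_D .$$
Integrating by parts the term containing $Eu_\e$, we get $\int\varphi^2|P|(\rho+d)\le C(1+I^{1/2})$. Thus $I\le C(1+I^{3/4})$, which proves the first estimate.

{\bf Step 2.} Let $x\in\Om'$, $r_0=\frac14\min\{1,\dist(\Om',\partial\Om)\}$, and $J(r)=\int_{B_r(x)}\D$. For $r\le r_0$, let $\varphi$ be a standard cut-off function between $B_r$ and $B_{2r}$. We test $-\Div\partial_k\sigma_\e=\partial_kf$ with $\varphi(\partial_ku_\e-v_k)$, where $v_k$ is the average of $\partial_ku_\e$ over $B_{2r}\setminus B_r$. By Poincar\'e's inequality,
$$J(r)\le C\|\nabla X\|_{L^2(B_{2r}\setminus B_r)}\|\nabla^2u_\e\|_{L^2(B_{2r}\setminus B_r)}+Cr^2\|\nabla^2u_\e\|_{L^2(B_{2r})}.$$
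Since $|\nabla^2u_\e|^2\le C|\nabla Y|^2\le C\D/\e$, this gives $J(r)\le C\e^{-1/2}(J(2r)-J(r)+r^2)$. Filling the hole, we obtain, for a small constant $c$,
$$J(r)+r^2\le(1-c\sqrt\e)\big(J(2r)+4r^2\big).$$
By Morrey's Dirichlet growth theorem, $X$ and $P$ are continuous.

Choose $t\in(r_0/2,r_0)$ with $\av d_t\le C\e$, which is possible by \eqref{eq:energy}. Let $n=\lceil\e^{-1/2}\rceil$ and $t_i=2^{-in}t$, so that $J(t_i)\le Ce^{-ci}$. Since $|\nabla d|^2\le\e\D$, inequality \eqref{eq:C1} yields
$$d(x)\le\av d_t+\sum_{i\ge0}\sqrt{n\,\e\,J(t_i)}\le C\e^{1/4}.$$

{\bf Step 3.} We keep $x,r,\varphi$ as in Step 2. If $s>0$, set $\tau=\Id$. If $s=0$, set $\tau=\sigma_\e-\bar m\,\Id$, where $\bar m$ is the average of $\frac12\tr\sigma_\e$ over $B_{2r}$. In both cases
$$\tau:p_\e\ge c|p_\e|,\qquad|\Div\tau|\le C,\qquad\|\tau\|_{L^2(B_{2r})}\le Cr .$$
For $s=0$, the last bound follows from Step 1, Poincar\'e's inequality, and the bound on $(\sigma_\e)_D$ given by Step 2. Let $v=u_\e-\mathsf r$, where $\mathsf r$ is given by \eqref{eq:korn} on $B_{2r}\setminus B_r$. Since norms of rigid motions on the disc and on the annulus are comparable, $\|v\|_{L^2(B_{2r})}\le C$. Integrating by parts,
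$$c\int_{B_r}|p_\e|\le\int\varphi\,\tau:(Ev-\CC^{-1}\sigma_\e)\le C\|v\|_{L^2(B_{2r}\setminus B_r)}+Cr\le C\int_{B_{2r}\setminus B_r}|p_\e|+Cr .$$
Filling the hole and iterating gives the third estimate.
\end{proof}

\section{Test functions adapted to the yield surface}\label{sec:4}

\subsection{Some geometrical preliminaries}

We view a third order tensor $T$ as the pair of matrices $T_k=(T_{ijk})_{ij}$. For $Z\in\Sigma$, let $\mathcal T_Z$ be the space of fully symmetric tensors such that $DG(Z):T_k=0$ for $k=1,2$. The map $T\mapsto(DG:T_k)_k$ sends the fully symmetric tensors onto $\R^2$. Indeed, its adjoint is the symmetrized product with $DG\ne0$, which is injective. Hence $\dim\mathcal T_Z=2$. By \eqref{eq:codazzi} and rotational invariance,
\begin{equation}\label{eq:tangent}
\dist(\nabla X,\mathcal T_{\Pi X})\le C(1+|\nabla G|)\quad\text{a.e.\ in }\Om'\cap\{X\in U\}.
\end{equation}

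\begin{defn}
A smooth function $\Psi:\Ms\to\R$ is \emph{admissible} if $D\Psi\ge0$ on $\partial K^*$ and if, for all $Z\in\Sigma$ and $T\in\mathcal T_Z$,
$$Q_Z(T):=D\Psi(Z)_{kl}\,D^2G(Z)[T_k,T_l]-DG(Z)_{ij}\,D^2\Psi(Z)[T_i,T_j]\ge0 .$$
\end{defn}

The purpose of this section is to prove the following result.

\begin{prop}\label{prop:test}
There are $q_0\ge1$ and $\lambda_*\in(0,1)$, depending only on $s$, with the following property. Let $a,b\in\Sigma$ satisfy $|b-a|=\lambda\vk_a$, where $\vk_a=\vk(a)$ and $0<\lambda\le\lambda_*$, and set $\Lambda=\lambda^{-q_0}$. Then there is an admissible function $\Psi$, with bounded third derivatives, such that:
\begin{itemize}
\item[(i)] $\Psi(Z)=0$ if $|Z-a|\le\vk_a/\Lambda$, and $D\Psi(Z)$ equals a constant matrix $A_0\ge\Lambda^{-1}\Id$ if $|Z-b|\le\vk_a/\Lambda$;
\item[(ii)] $|D\Psi|+\vk_a|D^2\Psi|\le\Lambda$ on $\Ms$;
\item[(iii)] $D^2\Psi(Z)=0$ if $\dist(Z,K^*)\le\vk_a/\Lambda$ and $\vk(Z)/\vk_a\notin[\Lambda^{-1},\Lambda]$.
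\end{itemize}
\end{prop}

When $s<1$, admissibility has a simple expression in terms of the Riemann invariants. Let $\beta=\sqrt{1-s^2}$. On $\{\vk>0,\ \rho>0\}$ we define
$$z=\int_0^m\frac{\beta\,dt}{1+st},\qquad\xi=z+\vartheta-\frac{sG}{\beta\vk},\qquad\eta=z-\vartheta-\frac{sG}{\beta\vk}.$$
Note that $\vk=e^{sz/\beta}$. The pair $(\xi,\eta)$ is defined up to multiples of $(2\pi,-2\pi)$. It provides coordinates on $\Sigma$, where $z=(\xi+\eta)/2$ ranges over $\R$. The terms containing $G$ are chosen so that
\begin{equation}\label{eq:Dxi}
D\xi=\frac{\Id-sN+\beta N'}{2\beta\vk}\ge0,\qquad D\eta=\frac{\Id-sN-\beta N'}{2\beta\vk}\ge0\qquad\text{on }\Sigma .
\end{equation}
The signs hold because $-sN\pm\beta N'$ has eigenvalues $1$ and $-1$. For a function $F$ on $\Sigma$ and $v\in\R^2$ we set
$$\Q[F](v)=F_\xi\,v_1^2+F_\eta\,v_2^2-4\beta F_{\xi\eta}\,v_1v_2 .$$

\begin{lem}\label{lem:riemann}
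Let $s<1$ and $Z\in\Sigma$. Then $Q_Z\ge0$ on $\mathcal T_Z$ if and only if $\Q[\Psi|_\Sigma]\ge0$ at $Z$.
\end{lem}

\begin{proof}
There are unit vectors $t_\pm$ with $2t_\pm\otimes t_\pm=\Id+sN\pm\beta N'$ and $2t_+\odot t_-=s\Id+N$. If $\vartheta=0$, they are $t_\pm=(\sqrt{(1+s)/2},\pm\sqrt{(1-s)/2})$, and the general case follows by rotation. Differentiating the parametrization $Z=m\Id+\vk N$ of $\Sigma$, we find
$$Z_\xi=\frac\vk\beta\,t_+\otimes t_+,\qquad Z_\eta=\frac\vk\beta\,t_-\otimes t_-,\qquad Z_{\xi\eta}=\frac{\vk}{2\beta^2}\,t_+\odot t_- .$$
Moreover, $DG:t_\pm\otimes t_\pm=0$ and $DG:t_+\odot t_-=\beta^2/2$. Therefore $\mathcal T_Z$ consists of the tensors
$$T_k=v_1(t_+)_kZ_\xi+v_2(t_-)_kZ_\eta,\qquad v\in\R^2.$$
Since $D\vartheta:Z_\xi=-D\vartheta:Z_\eta=\frac12$, we have $D^2G[T_k,T_l]=\frac\vk4(v_1t_+-v_2t_-)_k(v_1t_+-v_2t_-)_l$. Hence
\begin{align*}
D\Psi_{kl}\,D^2G[T_k,T_l]&=\frac\beta4\big(\Psi_\xi v_1^2+\Psi_\eta v_2^2\big)-\beta^2v_1v_2\,D\Psi:Z_{\xi\eta},\\
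DG_{ij}\,D^2\Psi[T_i,T_j]&=\beta^2v_1v_2\,D^2\Psi[Z_\xi,Z_\eta].
\end{align*}
As $\Psi_{\xi\eta}=D\Psi:Z_{\xi\eta}+D^2\Psi[Z_\xi,Z_\eta]$, we conclude that $Q_Z(T)=\frac\beta4\Q[\Psi](v)$.
\end{proof}

\subsection{Construction of the test functions}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
For any orthogonal matrix $O$, the map $L(Z)=O(Z-m(a)\Id)O^T/\vk_a$ preserves $K^*$ and divides $\vk$, $\rho$, and $G$ by $\vk_a$. If $\Psi$ is admissible, so is $\vk_a\Psi\circ L$. We may thus assume that $a={\rm diag}(1,-1)$, that is, $m(a)=\vartheta(a)=0$ and $\vk_a=1$. In this proof constants depend only on $s$, and $\lambda$ is small.

{\bf Step 1.} Suppose that $s<1$. We first construct a function with the required behavior near $a$ and $b$. Let $(\xi_b,\eta_b)$ be the coordinates of $b$ that are close to $(0,0)$. Up to a reflection, which exchanges $\xi$ and $\eta$, we may assume that $\bar\lambda:=|\xi_b|\ge|\eta_b|$. Then $\bar\lambda$ is comparable to $\lambda$.

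We choose smooth $2\pi$-periodic functions $\phi_1,\phi_2,\zeta_1,\zeta_2$ with values in $[0,1]$, whose derivatives of order $j\le3$ are bounded by $C\lambda^{-j}$, and such that on $[-\pi,\pi]$:
\begin{itemize}
\item $\phi_1=0$ within distance $\bar\lambda/10$ of $\{0,\xi_b\}$, and $\phi_1=1$ at distance at least $\bar\lambda/5$ from this set; the same holds for $\phi_2$ and $\{0,\eta_b\}$;
\item $\zeta_1(t)=0$ for $|t|\le\bar\lambda/5$, and $\zeta_1(t)=1$ for $|t|\ge2\bar\lambda/5$;
\item $\zeta_2(t)=0$ for $|t|\le2\bar\lambda$, and $\zeta_2(t)=1$ for $|t|\ge3\bar\lambda$.
\end{itemize}
Observe that $\phi_i=1$ wherever $\zeta_i'\ne0$. Let $\psi_i$ be the primitive of $\phi_i/\bar\phi_i$ that vanishes at $0$, where $\bar\phi_i\in[\frac12,1]$ is the mean of $\phi_i$. Then $\psi_i(t+2\pi)=\psi_i(t)+2\pi$, so that $\psi_1(\xi)+\psi_2(\eta)$ is single valued.

Let $s'=(1+s)/2$. We fix a smooth function $g(z)$, independent of $\lambda$, such that $g=m$ for $|z|\le1$, $g'>0$, $\beta|g''|\le s'g'$, and $g,g'$ are bounded. It is obtained by extending $\log(dm/dz)=sz/\beta-\log\beta$ from $[-1,1]$ to a function whose slope is bounded by $s'/\beta$ and equals $\mp s'/\beta$ near $\pm\infty$. We define
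$$\Psi_0=\psi_1(\xi)+\psi_2(\eta)+\lambda^3\big(\zeta_1(\xi)^2+\zeta_2(\eta)^2\big)\,g(z).$$
On a ball of radius $c\lambda$ around $a$ we have $\Psi_0=0$. On such a ball around $b$ we have $\Psi_0={\rm const}+\lambda^3m$.

On $\Sigma$, the gradient $D\Psi_0$ is a combination of $D\xi$, $D\eta$, and $\Id$, with coefficients
$$\psi_1'+2\lambda^3g\,\zeta_1\zeta_1',\qquad\psi_2'+2\lambda^3g\,\zeta_2\zeta_2',\qquad\lambda^3(\zeta_1^2+\zeta_2^2)\frac{\beta g'}{2\vk}.$$
They are nonnegative, so $D\Psi_0\ge0$ on $\Sigma$ by \eqref{eq:Dxi}. Next, any function $F$ of $z$ alone satisfies
\begin{equation}\label{eq:Qz}
\Q[F](v)=\tfrac12F'|v|^2-\beta F''v_1v_2\ge\tfrac12\big(F'-\beta|F''|\big)|v|^2 .
\end{equation}
In particular $\Q[g]\ge cg'|v|^2$. By Young's inequality,
$$\Q[\zeta_1^2g]=\zeta_1^2\Q[g]+2\zeta_1\zeta_1'g\,v_1^2-4\beta\zeta_1\zeta_1'g'\,v_1v_2\ge c\,\zeta_1^2g'|v|^2-C\lambda^{-2}\phi_1v_1^2 ,$$
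and similarly for $\zeta_2^2g$. Since $\Q[\psi_1+\psi_2]\ge\phi_1v_1^2+\phi_2v_2^2$, we obtain
\begin{equation}\label{eq:Q0}
\Q[\Psi_0]\ge c\lambda^3(\zeta_1^2+\zeta_2^2)\,g'\,|v|^2\quad\text{on }\Sigma .
\end{equation}
If $\frac12\le|z|\le1$, then $1\le|\xi+\eta|\le2$, so $\xi$ and $\eta$ cannot both lie within $3\bar\lambda$ of $2\pi\mathbb Z$. Hence
\begin{equation}\label{eq:strict}
\Q[\Psi_0]\ge c\lambda^3|v|^2\quad\text{on }\Sigma\cap\{\tfrac12\le|z|\le1\}.
\end{equation}

{\bf Step 2.} Still assuming $s<1$, we use the margin in \eqref{eq:strict} to make the function affine near the vertex and at infinity. Define $M$ by $e^{s'M/\beta}=\lambda^{-5}$. Let $h(z)$ be given by $h(0)=0$ and $h'=\lambda^4\zeta_0e^{\varrho}$, where:
\begin{itemize}
\item $\zeta_0\ge0$ is a fixed smooth function, equal to $0$ for $|z|\le\frac12$ and to $1$ for $|z|\ge1$;
\item $\varrho=s'|z|/\beta$ for $|z|\le M+1$, $\varrho'=s/\beta$ for $|z|\ge M+2$, and in between $\varrho$ is smooth, with $|\varrho'|\le s'/\beta$ and bounded higher derivatives.
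\end{itemize}
For $|z|\ge M+2$, the derivative $h'$ is proportional to $dm/dz$. Thus $h$ is an affine function of $m$ at each end, and it extends affinely to $\{\vk\le0\}$ if $s>0$. Let $\zeta(z)$ be a standard cut-off function, equal to $1$ for $|z|\le M$ and to $0$ for $|z|\ge M+1$. Let $\tilde\zeta$ be a fixed cut-off function, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$. We set
$$\Psi=\tilde\zeta(G/\vk)\,\zeta(z)\,\Psi_0+h(z).$$
The first term has compact support, on which $\rho$ and $\vk$ lie between $\lambda^C$ and $\lambda^{-C}$. Hence $\Psi$ is smooth on $\Ms$, its third derivatives are bounded, and (i)--(iii) hold for $q_0$ large, with $A_0=\frac12\lambda^3\Id$.

We check admissibility. On $\Sigma$ we have $D\Psi=\zeta D\Psi_0+(h'+\zeta'\Psi_0)\frac{\beta}{2\vk}\Id$. For $M\le|z|\le M+1$,
$$h'\ge\lambda^{-1},\qquad|\Psi_0|\le CM\le C|\log\lambda|,\qquad|(\Psi_0)_\xi|+|(\Psi_0)_\eta|\le C .$$
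It follows that $D\Psi\ge0$ on $\Sigma$, and at the vertex by continuity. As for $\Q[\Psi]$, it is nonnegative for $|z|\le\frac12$ by \eqref{eq:Q0}. For $\frac12\le|z|\le1$, we have $|\Q[h]|\le C\lambda^4|v|^2$, which is absorbed by \eqref{eq:strict}. For $|z|\ge1$, \eqref{eq:Qz} gives $\Q[h]\ge ch'|v|^2$. This suffices, because $\Q[\zeta\Psi_0]\ge0$ except when $M\le|z|\le M+1$, and there $\Q[\zeta\Psi_0]\ge-CM|v|^2$. Lemma~\ref{lem:riemann} completes the proof for $s<1$.

{\bf Step 3.} Suppose now that $s>1$. Then $DG$ is negative definite on $\Sigma$, so every convex function with $D\Psi\ge0$ is admissible. From $G(a)=G(b)=0$ and the subadditivity of $\rho$ we get $\rho(b-a)+s\,m(b-a)\ge0$. As $s>1$, the largest eigenvalue $m(b-a)+\rho(b-a)$ of $b-a$ is at least $c\lambda$. If $e$ is a corresponding unit eigenvector and $c'$ is a small constant, then $A_0=e\otimes e+c'\Id$ satisfies $\theta:=A_0:(b-a)\ge c\lambda$. We set
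$$\ell_1(Z)=A_0:(Z-a)-t,\qquad\ell_2(Z)=M'(m(Z)-1),$$
where $t\in\{\theta/3,2\theta/3\}$ is chosen so that $|\ell_1(Z_0)|\ge\theta/6$. We take the constant $M'$ so large that $\ell_2\le\ell_1-1$ near $a$, $b$, and $Z_0$, while $\ell_2\ge\max\{\ell_1,0\}+1$ on $\{m\ge2,\ \dist(\cdot,K^*)\le1\}$.

Let $\psi$ be the convolution of $t\mapsto\max\{t,0\}$ with a standard even mollifier of radius $\theta/12$. The function
$$\Psi=\psi\big(\ell_2+\psi(\ell_1-\ell_2)\big)$$
is convex and satisfies $D\Psi\ge0$, so it is admissible. On balls of radius $c\lambda$ it vanishes around $a$, equals $\ell_1$ around $b$, and is affine around $Z_0$. It equals $\ell_2$ near $\{m\ge2,\ \dist(\cdot,K^*)\le1\}$. Properties (i)--(iii) follow.
\end{proof}

\section{An oscillation estimate for the stress}\label{sec:5}

All discs in this section have radius at most $1$ and are compactly contained in $\Om'$.

\subsection{Distance from the yield surface}

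Let $\dep(Z)=\dist(Z,\Ms\setminus K^*)$ be the depth of $Z$ in the elastic domain. The first lemma is a uniform version, for the approximation, of the partial regularity of the elastic zone (compare with \cite{FS}).

\begin{lem}\label{lem:elastic}
There is $C_0$ with the following property. If $\omega\ge\|\nabla X\|_{L^2(B_R\setminus B_{R/2})}+R^\gamma$ and $\dep\av X_R\ge C_0\omega$, then $|\av X_t-\av X_R|\le C_0\omega$ for all $t\in(0,R]$.
\end{lem}

\begin{proof}
Let $J(t)=\int_{B_t}|\nabla X|^2$. We claim that, for a suitable constant $C_1$ and all $t\le R$,
\begin{equation}\label{eq:claim}
\dep\av X_t>C_1\sqrt{J(t)-J(t/2)}\quad\Longrightarrow\quad J(t/2)\le C\big(J(t)-J(t/2)+t^{2\gamma}\big).
\end{equation}
Choose $t'\in(t/2,t)$ as in \eqref{eq:C3}, and such that $t'$ is a Lebesgue point of $r\mapsto\int_{\partial B_r}|\nabla X|^2$. If $C_1$ is large, $X$ maps $\partial B_{t'}$ into the interior of $K^*$. By continuity, $P=0$ near this circle.

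Let $\varphi$ be radial, equal to $1$ on $B_{t'}$, and decreasing linearly to $0$ across a thin layer in which $P=0$. Set $Z=\av X_t$, and apply Lemma~\ref{lem:identity} with $\Phi=\varphi\,m(X-Z)$, $A=\frac12\varphi\,\Id$, and $W=m(X-Z)\nabla\varphi$. The Jacobian term equals $-\int(X-Z)_{il}\{Y_{ij},A_{kl}\}_{jk}$, and $Y=\Aa X$ where $\nabla\varphi\ne0$. Thus
$$c\int\varphi|\nabla X|^2\le C\int|\nabla\varphi|\,|X-Z|\,|\nabla X|+C\int\varphi\,(|\nabla X|+|P|).$$
We let the thickness of the layer tend to $0$. Then \eqref{eq:C3}, \eqref{eq:apriori}, and Young's inequality give \eqref{eq:claim}.

If $C_0>C_1$, the claim applies at $t=R$ and yields $J(R)\le C\omega^2$. Suppose that it applies at $t=2^{-i}R$ for all $i<j$. Filling the hole, we get $J(2^{-i}R)\le C\theta^i\omega^2$ for $i\le j$, with a fixed $\theta<1$. By \eqref{eq:C1},
$$|\av X_t-\av X_R|\le C_2\,\omega\quad\text{for }2^{-j}R\le t\le R,$$
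where $C_2$ depends neither on $j$ nor on $C_0$. If $C_0$ is large enough, then $\dep\av X_{2^{-j}R}\ge(C_0-C_2)\omega>C_1J(R)^{1/2}$, and the claim applies at $2^{-j}R$ as well. The lemma follows by induction.
\end{proof}

\begin{cor}\label{cor:depth}
Let $0<r<R$ and $\omega\ge\|\nabla X\|_{L^2(B_{2R}(x)\setminus B_{r/2}(x))}+R^\gamma$. If $|\av X_{x,r}-\av X_{x,R}|>C_0\omega$, then $\dep X\le C\omega$ on $\overline B_R(x)\setminus B_r(x)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:elastic}, $\dep\av X_{x,R}<C_0\omega$. If $\dep\av X_{x,t}$ reaches the value $C_0\omega$ as $t$ decreases from $R$ to $r$, the same lemma shows that it stays below $2C_0\omega$ from then on. Thus $\dep\av X_{x,t}\le2C_0\omega$ for $t\in[r,R]$.

If $|y-x|=t\in[r,R]$, then \eqref{eq:C2} gives $\dep\av X_{y,t/2}\le C\omega$. The disc $B_{t/2}(y)$ lies in $B_{2R}(x)\setminus B_{r/2}(x)$, so we can repeat the previous argument with center $y$. It gives $\dep\av X_{y,t'}\le C\omega$ for all $t'\le t/2$, and we let $t'\to0$.
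\end{proof}

\subsection{The main estimate}

Set $X_0=\sigma^*$. By \eqref{eq:coerc} and \eqref{eq:apriori}, $X\rightharpoonup X_0$ in $H^1(\Om')$ as $\e\to0$. From now on $\e$ runs along a sequence for which $|\nabla X|^2dx$ converges weakly* to a finite measure $\nu$ on $\Om'$. Then $\nu\ge|\nabla X_0|^2dx$. Note that $\nu$ may have atoms. For a fixed center $x$ and $0<r<R$ we set
$$\omega(r,R)=\nu\big(\overline B_{2R}(x)\setminus B_{r/2}(x)\big)^{1/2}+R^\gamma .$$

\begin{prop}\label{prop:key}
Let $q=4q_0+1$. For every $\delta\in(0,\frac12)$ there is $\lambda_0>0$ with the following property. Let $a=\av{X_0}_{x,R}$, $b=\av{X_0}_{x,r}$, and $\omega=\omega(r,R)$, and assume that
$$\vk(a)\ge\delta,\qquad|b-a|=\lambda\vk(a),\qquad0<\lambda\le\lambda_0,\qquad\omega\le\lambda^q .$$
Then
\begin{equation}\label{eq:key}
r\le e^{-1/\omega}R\qquad\text{and}\qquad\nu\big(\overline B_{2r}(x)\big)\le\lambda^{-q}\omega^3 .
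\end{equation}
\end{prop}

\begin{proof}
In this proof constants may also depend on $\delta$, and $\lambda_0$ is as small as needed. By \eqref{eq:C1} we have $\log(R/r)\ge\lambda^2\delta^2/\omega^2\ge1/\omega$. This is the first assertion, and it implies $16r\le R$. The radii $r,R$ are now fixed, and $\e$ is small in terms of all the other quantities.

{\bf Step 1.} We choose the test function. For small $\e$ we have $\|\nabla X\|_{L^2(B_{2R}\setminus B_{r/2})}+R^\gamma\le2\omega$, while $\av X_R\to a$ and $\av X_r\to b$. Corollary~\ref{cor:depth} and \eqref{eq:apriori} give
\begin{equation}\label{eq:near}
\dist(X,\partial K^*)\le C\omega\quad\text{on }\overline B_R\setminus B_r .
\end{equation}
By \eqref{eq:C3} and \eqref{eq:C1}, there are $R'\in(R/2,R)$ and $r'\in(4r,8r)$, depending on $\e$, such that
$$|X-a|\le C\omega\ \text{ on }\partial B_{R'},\qquad|X-b|\le C\omega\ \text{ on }\partial B_{r'} .$$
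In particular, the points $a',b'\in\partial K^*$ nearest to $a,b$ satisfy $|a'-a|+|b'-b|\le C\omega$. Thus they belong to $\Sigma$, $\hat\vk:=\vk(a')\ge\delta/2$, and $|b'-a'|/\hat\vk\in[\lambda/4,4\lambda]$. Let $\Psi$, $\Lambda$, $A_0$ be given by Proposition~\ref{prop:test} for the pair $a',b'$. They do not depend on $\e$, and $\Lambda\le C\lambda^{-q_0}$. Since $\omega\le\lambda^q$, the sets $X(\partial B_{R'})$ and $X(\partial B_{r'})$ lie in the interior of the two balls in property (i).

Let $\ell$ be the affine function that agrees with $\Psi$ near $b'$, and let $\mathcal A=B_{R'}\setminus B_{r'}$. We define
$$(\Phi,A)=\begin{cases}(\ell(X),A_0)&\text{in }B_{r'},\\(\Psi(X),D\Psi(X))&\text{in }\mathcal A,\\(0,0)&\text{outside }B_{R'}.\end{cases}$$
These fields are of class $H^1$, and $\partial_i\Phi=A:\partial_iX$. We apply Lemma~\ref{lem:identity} with $W=0$ and $Y=\Aa X+P$. Since $A$ and $P$ are bounded, their product belongs to $H^1_0$, and so $\int\{A_{kl}P_{ij},X_{il}\}_{jk}=0$. We arrive at
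\begin{equation}\label{eq:split}
I_1+I_2+I_3\le C\Lambda\int_{B_R}(|\nabla X|+|P|)+C\int_{\mathcal A}|P||\nabla A|,
\end{equation}
where
\begin{gather*}
I_1=\int A_{kl}\,\Aa\partial_kX:\partial_lX,\qquad I_2=\int A_{kl}\{(\Aa X)_{ij},X_{il}\}_{jk},\\
I_3=\int\Big(A_{kl}\,\partial_kP:\partial_lX-P_{ij}\{A_{kl},X_{il}\}_{jk}\Big).
\end{gather*}
By \eqref{eq:apriori}, the first term on the right of \eqref{eq:split} is at most $C\Lambda(R+R^{6\gamma})\le C\Lambda\omega^3$.

{\bf Step 2.} We estimate the elastic terms. Since $D\Psi\ge0$ on $\partial K^*$, property (ii) and \eqref{eq:near} imply $A\ge-C\Lambda\omega\,\Id$ on $\mathcal A$. The matrix $(\Aa\partial_kX:\partial_lX)_{kl}$ is nonnegative, so
\begin{equation}\label{eq:I1}
I_1\ge\frac c\Lambda\int_{B_{r'}}|\nabla X|^2-C\Lambda\omega^3 .
\end{equation}
Because $A$ is constant on $B_{r'}$, the value of $I_2$ does not change if we replace $X$ in $B_{r'}$ by another function with the same trace. We use an extension of $X|_{B_{2r'}\setminus B_{r'}}$, whose gradient has $L^2$ norm at most $C\omega$. As $\|\nabla A\|_{L^2}\le C\Lambda\omega$, Wente's inequality \eqref{eq:wente} on $B_{R'}$ gives
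\begin{equation}\label{eq:I2}
|I_2|\le C\Lambda\omega^3 .
\end{equation}

{\bf Step 3.} We turn to the plastic terms. Let $\bar X=\Pi X$, and let
$$\mathcal B=\{y\in\mathcal A:\ P(y)\ne0,\ D^2\Psi(X(y))\ne0\}.$$
The product $|P||\nabla A|$ vanishes a.e.\ outside $\mathcal B$. Recall that $\sup d\to0$. By property (iii), on $\mathcal B$ we have $X\in U$, and both $\rho(X)$ and $\rho(\bar X)$ lie in $[\hat\vk/(2\Lambda),2\Lambda\hat\vk]$. From \eqref{eq:dP}, \eqref{eq:coerc}, and \eqref{eq:apriori} we deduce
\begin{equation}\label{eq:onB}
\int_{\mathcal B}\mu|\nabla X|^2\le C\Lambda\hat\vk,\qquad\int_{\mathcal B}\mu|\nabla G|^2\le C\e^{1/4},\qquad\int_{\mathcal B}\mu\le CR^{6\gamma}\le C\omega^6 .
\end{equation}

The integrand of $I_3$ vanishes a.e.\ where $P=0$, and it is nonnegative in $B_{r'}$. At the points of $\mathcal A$ where $P\ne0$, we have $D\Psi(\bar X)\ge0$ and $|A-D\Psi(\bar X)|\le C\Lambda d$. By Lemma~\ref{lem:pointwise}, the integrand is therefore at least $-C\Lambda d\,\D$ on $\mathcal A\setminus\mathcal B$. On $\mathcal B$, formula \eqref{eq:dP} gives
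$$A_{kl}\,\partial_kP:\partial_lX\ge\mu\,D\Psi(\bar X)_{kl}\,D^2G(X)[\partial_kX,\partial_lX]-C\Lambda d\,\D ,$$
while \eqref{eq:codazzi} gives
\begin{align*}
-P_{ij}\{A_{kl},X_{il}\}_{jk}&=-P_{ij}\,\partial_jA_{kl}\,\partial_kX_{il}+P_{ij}\,\partial_kA_{kl}\,\partial_jX_{il}\\
&\ge-\mu\,DG(\bar X)_{ij}\,D^2\Psi(X)[\partial_iX,\partial_jX]+\mu\,\partial_kA_{kl}\,\partial_lG-C\mu|\nabla A| .
\end{align*}
Replacing $X$ by $\bar X$ in $D^2G$ and $D^2\Psi$ costs at most $C_\Psi\,d\,\mu|\nabla X|^2$, where $C_\Psi$ depends on $\Psi$, $\Lambda$, $\hat\vk$, but not on $\e$. The main terms then add up to $\mu\,Q_{\bar X}(\nabla X)$.

The coefficients of the quadratic form $Q_{\bar X}$ are bounded by $C\Lambda^2/\hat\vk$, and the form is nonnegative on $\mathcal T_{\bar X}$. In view of \eqref{eq:tangent} and of $|\nabla G|\le C|\nabla X|$,
$$Q_{\bar X}(\nabla X)\ge-\frac{C\Lambda^2}{\hat\vk}(1+|\nabla G|)(1+|\nabla X|).$$
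Since $|\nabla A|\le\Lambda|\nabla X|/\hat\vk$, we conclude that
\begin{multline*}
I_3-C\int_{\mathcal A}|P||\nabla A|\ge-\frac{C\Lambda^2}{\hat\vk}\int_{\mathcal B}\mu\,(1+|\nabla G|)(1+|\nabla X|)\\
-C_\Psi\,\e^{1/4}\Big(\int_{\Om'}\D+\int_{\mathcal B}\mu|\nabla X|^2\Big).
\end{multline*}
By \eqref{eq:onB} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:I3}
\liminf_{\e\to0}\Big(I_3-C\int_{\mathcal A}|P||\nabla A|\Big)\ge-C\Lambda^3\omega^3 .
\end{equation}

{\bf Step 4.} We insert \eqref{eq:I1}, \eqref{eq:I2}, and \eqref{eq:I3} into \eqref{eq:split}. Since $r'>4r$,
$$\nu(\overline B_{2r})\le\liminf_{\e\to0}\int_{B_{4r}}|\nabla X|^2\le C\Lambda^4\omega^3\le\lambda^{-q}\omega^3 .\qedhere$$
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:drift}
For every $\delta\in(0,\frac12)$ there is $\omega_*>0$ such that $\omega(r,R)\le\omega_*$ implies
$$|\av{X_0}_{x,r}-\av{X_0}_{x,R}|\le C\delta\big(1+\vk(\av{X_0}_{x,R})\big),$$
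where $C$ depends only on $s$.
\end{prop}

\begin{proof}
The curve $t\mapsto a(t)=\av{X_0}_{x,t}$ is continuous and takes values in $K^*$. If $\vk(a(t))<2\delta$ on $[r,R]$, then $s>0$ and the curve stays within $C\delta$ of the vertex, so there is nothing to prove. Otherwise, let $R_0$ be the largest $t\in[r,R]$ with $\vk(a(t))\ge2\delta$. Then $|a(R_0)-a(R)|\le C\delta$ and $\vk(a(R_0))\le\max\{2\delta,\vk(a(R))\}$.

Let $\lambda\le\min\{\lambda_0,\delta\}$ be small, with $\lambda_0$ as in Proposition~\ref{prop:key}, and set $\omega_*=\lambda^{2q}$. Given $R_j$, write $a_j=a(R_j)$ and $\lambda^{(j)}=2^{-j}\lambda$. Let $R_{j+1}$ be the largest $t\in[r,R_j)$ such that
$$|a(t)-a_j|=\lambda^{(j)}\vk(a_j).$$
If there is no such $t$, the construction stops. Since $|\vk(a_{j+1})-\vk(a_j)|\le s\lambda^{(j)}\vk(a_j)$, for small $\lambda$ we have
$$\delta\le\tfrac12\vk(a_0)\le\vk(a_j)\le2\vk(a_0).$$

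We claim that $\omega_j:=\omega(r,R_j)\le(\lambda^{(j)})^{2q}$. This is true for $j=0$. If it holds for $j$ and $R_{j+1}$ is defined, then $\omega(R_{j+1},R_j)\le\omega_j$, and Proposition~\ref{prop:key} applies to the radii $R_{j+1}<R_j$. Hence
$$\omega_{j+1}\le\nu(\overline B_{2R_{j+1}})^{1/2}+R_{j+1}^\gamma\le(\lambda^{(j)})^{-q/2}\omega_j^{3/2}+e^{-\gamma/\omega_j}\le(\lambda^{(j)}/2)^{2q},$$
provided $\lambda$ is small in terms of $q$ and $\gamma$. This proves the claim.

Since $\omega_j\ge r^\gamma$, the construction stops at some index $n$. By continuity, $|a(r)-a_n|<\lambda^{(n)}\vk(a_n)$. Therefore
$$|a(r)-a_0|\le\sum_{j=0}^n\lambda^{(j)}\vk(a_j)\le4\delta\,\vk(a_0),$$
and the proposition follows.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in\Om'$. Whether or not $x$ is an atom of $\nu$, we have $\nu(\overline B_{2R}(x)\setminus\{x\})\to0$ as $R\to0$. Hence $\sup_{r<R}\omega(r,R)\to0$. Applying Proposition~\ref{prop:drift} with $\delta=\frac14$, we see that $\av{X_0}_{x,r}$ stays bounded as $r\to0$. Applying it with arbitrary $\delta$, we see that $\av{X_0}_{x,r}$ has a limit $\hat X(x)$. This limit equals $X_0(x)$ at every Lebesgue point.

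Let $y\to x$, with $t=|y-x|>0$. By \eqref{eq:C1} and \eqref{eq:C2}, $\av{X_0}_{y,t/4}\to\hat X(x)$. Moreover $\overline B_{t/2}(y)\subset\overline B_{2t}(x)\setminus\{x\}$, so that $\nu(\overline B_{t/2}(y))\to0$. For any $\delta$, we may thus apply Proposition~\ref{prop:drift} with center $y$, $R=t/4$, and $r\to0$, as soon as $t$ is small. We obtain
$$\limsup_{y\to x}|\hat X(y)-\hat X(x)|\le C\delta\big(1+\vk(\hat X(x))\big).$$
Since $\delta$ and $\Om'$ are arbitrary, $\hat X^*$ is a representative of $\sigma$ that is continuous in $\Om$.
\end{proof}

\section{Strong form of the flow rule}\label{sec:6}

We now identify $\sigma$ with its continuous representative. Let $H(\cdot)=\sup_{\tau\in K}\tau:(\cdot)$ be the support function of $K$. Let $u$ be a function of bounded deformation, so that $u\in L^2(\Om;\R^2)$, and let $p=Eu-\CC^{-1}\sigma$. Following \cite{KT}, the duality between $\sigma$ and $p$ is the distribution
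$$\langle[\sigma:p],\varphi\rangle=\int_\Om\Big(\varphi\,f\cdot u-\sigma:(u\odot\nabla\varphi)-\varphi\,\sigma:\CC^{-1}\sigma\Big),\qquad\varphi\in C_c^\infty(\Om).$$
The weak form of the flow rule in \eqref{eq:hencky} is the identity
\begin{equation}\label{eq:weakflow}
H\Big(\frac{dp}{d|p|}\Big)|p|=[\sigma:p]\quad\text{in }\Om .
\end{equation}

\begin{thm}\label{thm:flow}
Under the assumptions of Theorem~\ref{thm:main}, let $(u,p)$ be any pair as above satisfying \eqref{eq:weakflow}. Then
$$\frac{dp}{d|p|}(x)\in N_K(\sigma(x))\quad\text{for $|p|$-a.e.\ }x\in\Om .$$
In particular, the elastic zone $\{\sigma\in{\rm int}\,K\}$ is open and $p$ vanishes there. On the open set $\{\sigma_D\ne0\}$, the direction of $p$ is the continuous function
$$\frac{dp}{d|p|}=\frac1{\sqrt{1+2\alpha^2}}\Big(\frac{\sigma_D}{|\sigma_D|}+\alpha\,\Id\Big).$$
In this set, the jump set of $u$ is tangent, $\mathcal H^1$-almost everywhere, to one of two continuous fields of directions if $\alpha<1/\sqrt2$, and it is $\mathcal H^1$-negligible if $\alpha>1/\sqrt2$.
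\end{thm}

\begin{proof}
Let $\sigma_j$ be mollifications of $\sigma$. For $\varphi\in C^\infty_c(\Om)$, integration by parts gives
$$\int\varphi\,\sigma_j:dp=-\int\Big(\varphi\,\Div\sigma_j\cdot u+\sigma_j:(u\odot\nabla\varphi)+\varphi\,\sigma_j:\CC^{-1}\sigma\Big).$$
By Theorem~\ref{thm:main}, $\sigma_j\to\sigma$ locally uniformly, and $\Div\sigma_j\to-f$ locally uniformly as well. Hence $[\sigma:p]$ is the product of the continuous function $\sigma$ with the measure $p$. Then \eqref{eq:weakflow} reads $H(dp/d|p|)=\sigma:dp/d|p|$ $|p|$-a.e., which is the normality condition. The next two assertions follow from the form of $N_K$.

On the jump set of $u$ we have $p=(u^+-u^-)\odot n\,\mathcal H^1$, where $n$ is the unit normal. The tangent $n^\perp$ thus satisfies $(\sigma_D/|\sigma_D|+\alpha\,\Id)n^\perp\cdot n^\perp=0$. The matrix in parentheses has eigenvalues $\alpha\pm1/\sqrt2$. This equation therefore defines two directions, depending continuously on $\sigma$, if $\alpha<1/\sqrt2$, and none if $\alpha>1/\sqrt2$.
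\end{proof}

\end{document}
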